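# The sharp lower bound and a gap for the blow-up rate of the mass-critical gKdV equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $H^1$ solutions of $u_t+(u_{xx}+u^5)_x=0$ that blow up at a finite time $T$ with one bubble. This class contains every finite-time blow-up solution with mass close to that of the ground state. No spatial decay is assumed. We prove that either $\|u_x(t)\|_{L^2}\sim C(T-t)^{-2/5}$ or $(T-t)^{3/7}\|u_x(t)\|_{L^2}\to\infty$. Both exponents are optimal. We also prove that the solution minus the bubble converges strongly in $L^2$. In the first case the limit has a jump, which determines $C$. In the second case it belongs to $H^1$. For one-bubble solutions, this answers two questions of Martel and Pilod.

## 1. Introduction

The equation
$$u_t+(u_{xx}+u^5)_x=0,\qquad x\in\mathbb R, \tag{1.1}$$
is locally well posed in $H^1$ [KPV1]. It conserves $\|u\|_2$ and $E(u)=\frac12\int u_x^2-\frac16\int u^6$. If the maximal time $T$ is finite, then $\|u_x(t)\|_2\to\infty$ as $t\uparrow T$. The ground state $Q=(3\,\mathrm{sech}^2 2x)^{1/4}$ solves $Q''+Q^5=Q$ and has $E(Q)=0$. We write $Q_{\lambda,\sigma}(x)=\lambda^{-1/2}Q((x-\sigma)/\lambda)$.

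### Previous results

Kenig, Ponce and Vega [KPV2] proved the scaling bound $\|u_x(t)\|_2\ge c(T-t)^{-1/3}$. Under the condition
$$\|u\|_2^2<\|Q\|_2^2+\alpha_*,\qquad \alpha_*>0\text{ small}, \tag{1.2}$$
Martel and Merle [MM2] proved that the rescaled solution converges weakly to $\pm Q$ and that
$$(T-t)^{1/3}\|u_x(t)\|_2\to\infty .$$
To my knowledge this is still the best lower bound under (1.2). For data close to $Q$ that also satisfy a weighted bound on $x>0$, Martel, Merle and Raphaël [MMR1] proved that blow-up near the soliton family has rate $(T-t)^{-1}$ and leaves an $H^1$ residue.

Without the weighted bound, many rates $(T-t)^{-\nu}$ occur. Solutions have been constructed for:

- $\nu>11/13$, by Martel, Merle and Raphaël [MMR3];
- $1/2<\nu<1$, by Manatova [Ma];
- $\nu=2/5$, by Martel and Pilod [MP1];
- $3/7<\nu<1/2$, by Martel and Pilod [MP2].

It was conjectured in [MP1] that every $\nu\in(1/3,1/2)$ occurs. The later paper [MP2, §1.3] poses the following open problems, numbered as there.

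- **Problem 1.** Does every solution that blows up at a finite point have a residue in $H^1$? This was open even for the solution of [MP1].
- **Problem 3.** Are $\nu=2/5$ and $\nu>3/7$ the only possible power rates in $H^1$?

### New results

**Definition.** An $H^1$ solution that blows up at $T<\infty$ is a *$\delta$-one-bubble solution* if, possibly after replacing $u$ by $-u$, there is $\rho>0$ with the following property. For every $t$ close to $T$ one can write $u(t)=Q_{\lambda_0(t),\sigma_0(t)}+r_0(t)$ with
$$\lambda_0\|\partial_xr_0\|_2\le\delta,\qquad \|r_0\|_{L^2(I)}\le\delta\quad\text{for every interval $I$ of length }\rho. \tag{1.3}$$

Given $\delta$, if $\alpha_*$ is small then every finite-time blow-up solution satisfying (1.2) is of this type, by [MM2, Lemma 1]. The definition also allows arbitrarily large mass. For instance, it holds whenever $\lambda_0\|\partial_xr_0\|_2\to0$ and $\{r_0(t)\}$ is precompact in $L^2$.

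**Theorem.** There is a universal $\delta>0$ such that the following holds. Let $u$ be a $\delta$-one-bubble solution, with its sign chosen as in (1.3). Then there are $C^1$ functions $\lambda>0$ and $\sigma$, and a function $u^*\in L^2\cap L^\infty$, such that as $t\uparrow T$
$$u(t)-Q_{\lambda(t),\sigma(t)}\to u^*\ \text{ in }L^2,\qquad \lambda(t)\|u_x(t)\|_2\to\|Q'\|_2,\qquad \sigma(t)\to x_*\in\mathbb R\cup\{+\infty\}.$$
The difference $u-Q_{\lambda,\sigma}$ stays bounded in $L^\infty$. Exactly one of the following alternatives holds.

**(I)** The point $x_*$ is finite, $\operatorname{sgn}(x-x_*)\,u^*\in H^1(\mathbb R)$, $J:=u^*(x_*-)=-u^*(x_*+)>0$, and
$$\lambda(t)\sim\Big(\frac{10J}{\|Q\|_{L^1}}\,(T-t)\Big)^{2/5}.$$

**(II)** We have $u^*\in H^1(\mathbb R)$ and $\lambda(t)=o\big((T-t)^{3/7}\big)$. If $x_*$ is finite, then $u^*(x_*)=0$.

**Corollary.** There is $\alpha_*>0$ such that, for every $H^1$ solution satisfying (1.2) and blowing up at $T<\infty$, the limit
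$$\lim_{t\uparrow T}(T-t)^{2/5}\|u_x(t)\|_2\in(0,\infty]$$
exists. If it is infinite, then $(T-t)^{3/7}\|u_x(t)\|_2\to\infty$. In particular, no rate $\nu\in(\frac13,\frac25)\cup(\frac25,\frac37]$ occurs.

The solutions of [MP1] and [MP2] can be chosen to satisfy (1.2), so $2/5$ and $3/7$ are optimal. For one-bubble solutions the answer to Problem 3 is yes. The answer to Problem 1 is no: the solution of [MP1], taken with small remainder, has a residue with a jump, as its ansatz suggested. Alternative (I) is the only exception among one-bubble solutions. Nothing is claimed here about blow-up outside this class, such as multi-bubble blow-up.

### The idea

In their construction of three-solitons, Lan and Yuan [LY] treat a soliton that sits on the flat tail of another one. They absorb the tail with the bounded resonance of the linearized flow, and they control the remainder by an energy with a monotone weight. The resonance and the odd profile $Z$ below appear earlier in [MP1]; see also [MMR3].

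We treat the unknown radiation of an arbitrary solution as such a tail. Its heights on the two sides of the soliton become modulation parameters, and the tails are not cut off. The remainder is then not in $L^2$, but it can be estimated in $\dot H^1$.

For this estimate we modify the energy–virial functional of [MMR1]. The $L^2$ weight is truncated to the right of the soliton, and Kato smoothing [K] at the $\dot H^1$ level pays for the truncation. This removes the need for decay.

The estimate shows that $\lambda^{1/2}$, as a function of the distance travelled by the soliton, behaves like a positive $H^2$ function. Such a function vanishes either to order exactly $1$ or faster than order $3/2$. These two cases give the exponents $2/5$ and $3/7$.

## 2. Preliminaries

Let $(\cdot,\cdot)$ be the $L^2$ pairing, and put
$$L=-\partial_y^2+1-5Q^4,\qquad \Lambda=\tfrac12+y\partial_y,\qquad m_0=\tfrac14\int Q,\qquad \omega=e^{-|y|/2}.$$
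Then $\int\Lambda Q=-2m_0$. Let $\mathcal Y$ be the space of smooth functions $h$ such that each $h^{(k)}$, $k\geq 0$, is bounded by a polynomial times $e^{-|y|}$. We use the following known facts.

**(F1)** [MMR1, Lemma 2.1]. We have $LQ'=0$, $L\Lambda Q=-2Q$ and $(Q,\Lambda Q)=0$. If $h\in\mathcal Y$ is even or odd and $(h,Q')=0$, then $Lf=h$ has a solution $f\in\mathcal Y$ of the same parity.

**(F2)** There is $c_0\in(0,1)$ such that for all $f\in H^1$, both $(Lf,f)$ and
$$H(f):=\int 3f_y^2+f^2-5Q^4f^2+20yQ^3Q'f^2$$
are bounded below by
$$c_0\|f\|_{H^1}^2-c_0^{-1}\big[(f,Q)^2+(f,\Lambda Q)^2+(f,y\Lambda Q)^2\big].$$
For $L$ this is [MMR1, Lemma 2.1]. For $H$ it is [MM1, Proposition 4], restated in [MMR1, Lemma A.2].

**(F3)** [KPV1, K]. The flow is continuous in $H^1$ on compact time intervals and preserves the Schwartz class.

We need three profiles.

* Let $Y\in\mathcal Y$ be even with $LY=Q^4$, and let $R=1+5Y$. Then $LR=1$ and $(R,Q)=-\frac12(LR,\Lambda Q)=m_0$.

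* Let $h=\int_0^y\Lambda Q$. The function $h-Lh\in\mathcal Y$ is odd and orthogonal to $Q'$. By (F1) there is an odd $Z\in h+\mathcal Y$ with $LZ=h$. Thus
$$(LZ)'=\Lambda Q,\qquad Z'\in\mathcal Y,\qquad Z(\pm\infty)=\mp m_0 .$$

* Since $yZ'$ is odd, $\int_{-\infty}^y zZ'(z)\,dz$ is even and lies in $\mathcal Y$. By (F1) there is an even $Z_2\in\mathcal Y$ with
$$(LZ_2)'=yZ'+10(Q^3Z^2)'.$$

For small real $b,p$ we set
$$V=bZ+pR+b^2Z_2,\qquad a=|b|+|p|.$$
The limits of $V$ at $\pm\infty$ are $p\mp m_0b$.

**Constants.** We first choose a large universal constant $B$, and we choose $\delta$ last. Until $B$ is fixed, $c$, $C$ and $O(\cdot)$ denote absolute constants, while $C_B$, $\lesssim$ and $\simeq$ may depend on $B$. None of them depends on $u$, $\rho$ or $\delta$.

## 3. The decomposition

The scaling $u\mapsto\ell^{-1/2}u(t/\ell^3,x/\ell)$ multiplies $\rho$ by $\ell$ and $E$ by $\ell^{-2}$, and it preserves the statement of the Theorem. Also, (1.3) and $\|u_x\|_2\to\infty$ imply $\lambda_0\to0$. So we may assume that (1.3) holds on $[t_0,T)$ and that
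$$|E(u)|<1,\qquad 1+\|u\|_2+\|Q\|_2<\rho,\qquad \lambda_0\le\delta. \tag{3.1}$$
The lemmas of Sections 3 and 4 use only (1.3) and (3.1), not the fact that $u$ blows up.

### 3.1. Modulation

Fix a nonnegative $\theta_0\in C_c^\infty(0,1)$ of integral $1$, and let $\theta=\theta_0(\cdot-B)$. We write
$$\lambda^{1/2}u(t,\lambda y+\sigma)=Q+\eta,\qquad \eta=V+\varepsilon,$$
and we choose $(\lambda,\sigma,b,p)$ so that
$$(\varepsilon,Q)=(\varepsilon,\theta)=(\varepsilon,\Lambda Q)=(\varepsilon,y\Lambda Q)=0. \tag{3.2}$$

To see that this is possible, pair $Q,\theta,\Lambda Q,y\Lambda Q$ (rows) with $R,Z,\Lambda Q,Q'$ (columns). The resulting matrix is
$$\begin{pmatrix}m_0&0&0&0\\ 1&-m_0&0&0\\ (R,\Lambda Q)&0&\|\Lambda Q\|_2^2&0\\ 0&(Z,y\Lambda Q)&0&\|\Lambda Q\|_2^2\end{pmatrix}, \tag{3.3}$$
up to an error $O(e^{-B/2})$ in the second row. It is invertible for large $B$.

By (1.3) and (3.1), $\lambda_0^{1/2}u(t,\lambda_0\cdot+\sigma_0)$ is $O(\delta)$-close to $Q$ in $L^\infty$. The implicit function theorem gives a locally unique solution of (3.2) with
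$$|\lambda/\lambda_0-1|+|\sigma-\sigma_0|/\lambda_0+a\lesssim\delta .$$
Any two pairs $(\lambda_0,\sigma_0)$ satisfying (1.3) are $O(\delta)$-close in the same sense, so these local solutions agree. The parameters are $C^1$ in time because $u\in C^1_tH^{-2}$. Moreover, $\|\eta\|_2\le\rho$ and
$$\lambda+a+\|\eta\|_\infty+\|\varepsilon\|_\infty+\|\varepsilon_y\|_2+\sup_{|I|=\rho/\lambda}\|\eta\|_{L^2(I)}\lesssim\delta. \tag{3.4}$$

Define
$$X=\|\varepsilon_y\|_2+\lambda,\qquad d^2=\int\omega\varepsilon^2,\qquad d_B=\|\varepsilon\|_{L^2(B,B+1)} .$$
Since $(\varepsilon,\theta)=0$, the function $\varepsilon$ vanishes at some $y_0\in[B,B+1]$. Hence
$$|\varepsilon(y)|\lesssim(1+|y|)^{1/2}\|\varepsilon_y\|_2,\qquad d_B\lesssim d\lesssim X. \tag{3.5}$$

**Lemma 1.** We have $a^2+\|\eta\|_\infty^2+|p|\lesssim X$ and $\int\eta^6\lesssim\delta X^2$.

*Proof.* Let $\ell=1/X$, so that $\delta^{-1}\lesssim\ell\le\rho/\lambda$. By (3.4), every interval of length $\ell$ contains a point where $|\eta|\lesssim X^{1/2}$.

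Take such a point in each of the intervals $\pm[\ell,2\ell]$. At these points $|V|\lesssim X^{1/2}$ by (3.5), while $V=p\mp m_0b+O(e^{-\ell/2}a)$. Thus $a\lesssim X^{1/2}$. On any interval of length $\ell$, the oscillation of $\eta$ is at most $Ca+\ell^{1/2}\|\varepsilon_y\|_2$. Therefore $\|\eta\|_\infty\lesssim X^{1/2}$.

It follows that $\int_{|y|\le\rho/\lambda}\eta^6\lesssim\delta^2X^2$. Divide the rest of the line into intervals $I$ of length $\rho/\lambda$, and sum the Gagliardo–Nirenberg inequalities
$$\int_I\eta^6\le C\|\eta\|_{L^2(I)}^4\int_I\big(\eta_y^2+|I|^{-2}\eta^2\big).$$
Since $\|\eta\|_2\le\rho$ and $\int_{|y|>1/\lambda}V_y^2\lesssim\lambda^2$, the sum is $\lesssim\delta^4X^2$.

Finally,
$$\lambda^2E(u)=E(Q+\eta)=-(Q,\eta)+\tfrac12\|\eta_y\|_2^2+O\Big(\|\eta\|_\infty^2+\int\eta^6\Big).$$
Here $(Q,\eta)=m_0p+O(b^2)$ and $\|\eta_y\|_2\lesssim a+X$. This gives $|p|\lesssim X$. ∎

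### 3.2. The equations

Let $s=\int_{t_0}^t\lambda^{-3}dt'$, and set
$$\beta=\frac{\lambda_s}{\lambda},\quad \gamma=\frac{\sigma_s}{\lambda}-1,\quad m=\beta+b,\quad n_1=b_s-\tfrac12\beta b,\quad n_2=p_s-\tfrac12\beta p .$$
Let $N(\eta)=10Q^3\eta^2+10Q^2\eta^3+5Q\eta^4$. Equation (1.1) becomes
$$\eta_s=-\eta_{yyy}+(1+\gamma)\eta_y-(\eta^5)_y+\beta\Lambda\eta+G, \tag{3.6}$$
where
$$G=\beta\Lambda Q+\gamma Q'-\big(5Q^4\eta+N(\eta)\big)_y .$$

The profiles satisfy $(LV)_y=b\Lambda Q+b^2yZ'+10b^2(Q^3Z^2)'$. Substituting $\eta=V+\varepsilon$ in (3.6) gives
$$\varepsilon_s=\mathcal T+\beta\Lambda\varepsilon+\gamma\varepsilon_y-(\eta^5)_y+F, \tag{3.7}$$
where
$$\mathcal T=(L\varepsilon)_y+m\Lambda Q+\gamma Q'-n_1Z-n_2R$$
and
$$F=\big(10b^2Q^3Z^2-N(\eta)\big)_y+mb\,yZ'+\beta p\,yR'+\beta b^2(\Lambda Z_2-Z_2)-2bn_1Z_2+\gamma V_y .$$

Put $\mathfrak m=|m|+|\gamma|+|n_1|+|n_2|$. The derivative of $10b^2Q^3Z^2-N(V)$ is $O((a^3+a|p|)Q)$, and $a^3+a|p|\lesssim aX$ by Lemma 1. Since $|\beta|\le a+|m|$, we obtain
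$$|F|\lesssim\omega^{3/2}\big(aX+\delta(\mathfrak m+|\varepsilon|+|\varepsilon_y|)\big). \tag{3.8}$$

**Lemma 2.** For $B$ large and $\delta$ small,
$$|m|+|\gamma|\le C(d+d_B)+C_B\,aX,\qquad |n_1|+|n_2|\le C(d_B+e^{-B/2}d)+C_B\,aX .$$

*Proof.* Pair (3.7) with each of the four test functions $\Theta$ in (3.2), and move the derivatives onto $\Theta$. The left side vanishes. The terms other than $\mathcal T$ contribute $\lesssim\mathfrak e:=aX+\delta(d+\mathfrak m)$.

The term $((L\varepsilon)_y,\Theta)=-(\varepsilon,L\Theta')$ vanishes for $\Theta=Q$. It is $O(d_B)$ for $\Theta=\theta$, and $O(d)$ in the other two cases. So (3.3) gives
$$\begin{aligned}|n_2|&\le C_B\mathfrak e,\\ |n_1|&\le C\big(d_B+|n_2|+e^{-B/2}(|m|+|\gamma|)\big)+C_B\mathfrak e,\\ |m|+|\gamma|&\le C(d+|n_1|+|n_2|)+C_B\mathfrak e .\end{aligned}$$
For $B$ large and then $\delta$ small, these imply $\mathfrak m\lesssim d+aX$. Hence $C_B\mathfrak e\le e^{-B/2}d+C'_BaX$ for small $\delta$, and the lemma follows. ∎

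In particular,
$$\mathfrak m\lesssim d+aX,\qquad |\beta|+|\gamma|\lesssim a+d\lesssim\delta,\qquad |G|\lesssim\omega^{3/2}(a+d+|\varepsilon|+|\varepsilon_y|). \tag{3.9}$$

## 4. The main estimate

**Proposition.** There is a constant $C(u)$ such that $X\le C(u)\lambda$ on $[t_0,T)$ and
$$\int_{t_0}^T\Big(a^2+\lambda^{-2}\int\omega(\varepsilon^2+\varepsilon_y^2)\,dy\Big)\frac{dt}{\lambda^3}\le C(u). \tag{4.1}$$

We prove this on each compact interval $[t_0,t_1]$, with a constant that depends only on $\rho$ and on an upper bound for $1/\lambda(t_0)$. By (F3), $u$ is the limit in $C([t_0,t_1],H^1)$ of Schwartz solutions. These satisfy (1.3) and (3.1) with $2\delta$ in place of $\delta$, and their parameters converge uniformly to those of $u$.

So **in this section we assume that $u$ is a Schwartz solution.** Then $\eta$ and $\varepsilon_y$ are Schwartz functions of $y$, and $\varepsilon$ is bounded.

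### 4.1. The functional

Let $\psi(y)=\frac2\pi\arctan e^{y/2}$. Then
$$\psi'=\tfrac1{2\pi}\operatorname{sech}\tfrac y2,\qquad |\psi''|\le\tfrac12\psi',\qquad |\psi'''|\le\tfrac14\psi',\qquad 0<\psi\le\min(1,e^{y/2}).$$
Fix a smooth $\chi:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Set
$$\psi_B=\psi(\cdot-B),\qquad \Psi=1+B^4\psi_B,\qquad \phi=e^{y/B}\chi^2(y-B),\qquad U=\phi-5Q^4,$$
and define
$$\mathcal Q(h,k)=\int\Psi h_yk_y+Uhk,\qquad \mathcal F=\mathcal Q(\varepsilon,\varepsilon)-\frac13\int\Psi\eta^6 .$$

Let $f=e^{y/(2B)}\chi(y-B)\,\varepsilon$. The dissipation is $D=D_1+D_2$, where
$$D_1=\|f\|_{H^1}^2,\qquad D_2=\int e^{-|y-B|/2}(\varepsilon^2+\varepsilon_y^2+\varepsilon_{yy}^2).$$
Considering $y\le B$ and $y\ge B$ separately, we see that
$$\int\big(\omega+e^{y/B}\mathbf 1_{y<B+1}\big)(\varepsilon^2+\varepsilon_y^2)\le CD,\qquad d_B^2\le CD_2,\qquad \int\omega\varepsilon_{yy}^2\lesssim D. \tag{4.2}$$

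Since $\varepsilon(y_0)=0$, integration by parts on each side of $y_0$ gives $\int e^{-|y-y_0|/2}\varepsilon^2\le16\int e^{-|y-y_0|/2}\varepsilon_y^2$. Therefore
$$D_2\le C\int\psi_B'(\varepsilon_y^2+\varepsilon_{yy}^2). \tag{4.3}$$
This inequality is the purpose of the condition $(\varepsilon,\theta)=0$.

**Lemma 3.** For $B$ large and $\delta$ small, $\mathcal F+\lambda^2\simeq X^2$.

*Proof.* By (3.5), $\mathcal Q(\varepsilon,\varepsilon)\lesssim\|\varepsilon_y\|_2^2$. In view of Lemma 1, it remains to show that $\mathcal Q(\varepsilon,\varepsilon)\ge cS$, where $S=\int\varepsilon_y^2+\phi\varepsilon^2$.

We have $\varepsilon(y)^2\le C(1+|y|)S$. Let $\chi_1$ be a cutoff with values in $[0,1]$, equal to $1$ on $|y|\le\sqrt B$, supported in $|y|\le2\sqrt B$, and with $|\chi_1'|\le CB^{-1/2}$. Put $h=\chi_1\varepsilon$, and let $o(\cdot)$ refer to $B\to\infty$.

On the support of $\chi_1$ we have $\phi=1+o(1)$, so $\|h\|_{H^1}^2\le(1+o(1))S$. Also $\int Q^4(\varepsilon^2-h^2)=o(S)$. By (3.2), the three scalar products of $h$ in (F2) are $o(S^{1/2})$. Hence
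$$5\int Q^4\varepsilon^2\le(1-c_0)\|h\|_{H^1}^2+o(S)\le(1-c_0/2)S .$$
Since $\Psi\ge1$, the claim follows. ∎

**Lemma 4.** For $B$ large and $\delta$ small,
$$\mathcal F_s-2\beta\mathcal F\le-cB^{-1}D+C_B\,a^2X^2 .$$

*Proof.* We have $\mathcal F_s=2\mathcal Q(\varepsilon,\varepsilon_s)-2\int\Psi\eta^5\eta_s$. We insert (3.7) in the first term and (3.6) in the second. For a Schwartz function $k$,
$$\mathcal Q(\varepsilon,k)=(L\varepsilon,k)+((\phi-1)\varepsilon,k)+B^4\int\psi_B\varepsilon_yk_y. \tag{4.4}$$

*Step 1: the term $(L\varepsilon)_y$.* Take $k=(L\varepsilon)_y$ in (4.4). We have $2(L\varepsilon,k)=[\varepsilon^2]_{-\infty}^{+\infty}$. This cancels the boundary term in
$$2\int(\phi-1)\varepsilon\varepsilon_y=-[\varepsilon^2]_{-\infty}^{+\infty}-\int\phi'\varepsilon^2 .$$
There are no other boundary terms. Integration by parts gives $2\mathcal Q(\varepsilon,(L\varepsilon)_y)=-\mathcal V-B^4\mathcal W$, where
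$$\mathcal V=\int\phi'(3\varepsilon_y^2+\varepsilon^2-5Q^4\varepsilon^2)-\phi'''\varepsilon^2+20(\phi-1)Q^3Q'\varepsilon^2,$$
$$\mathcal W=\int3\psi_B'\varepsilon_{yy}^2+(\psi_B'-\psi_B''')\varepsilon_y^2+10\psi_B\varepsilon_y(Q^4\varepsilon)_{yy}.$$

In the last term of $\mathcal W$, integrate $\varepsilon_y\varepsilon_{yy}$ by parts and use $\psi_B+\psi_B'\le Ce^{(y-B)/2}$. This term is then $O(e^{-B/2}D)$. By (4.3),
$$\mathcal W\ge cD_2-Ce^{-B/2}D .$$

On $y\le B$, the integrand of $\mathcal V$ equals
$$\frac1B\Big[3\Big(f_y-\frac f{2B}\Big)^2+f^2-5Q^4f^2-\frac{f^2}{B^2}+20B(1-e^{-y/B})Q^3Q'f^2\Big].$$
Since $|B(1-e^{-y/B})-y|\le B^{-1}y^2e^{|y|/B}$, the bracket is the integrand of $H(f)$ up to $O(B^{-1}(f^2+f_y^2))$. The region $y\ge B$ contributes $O(D_2)$ to both $\mathcal V$ and $H(f)$. Thus
$$\mathcal V\ge B^{-1}H(f)-CB^{-2}D_1-CD_2 .$$

Next, $|f-\varepsilon|\le CB^{-1}|y\varepsilon|$ on $\mathbb R$. By (3.2), the scalar products of $f$ in (F2) are $O(B^{-1}d)$. So $H(f)\ge c_0D_1-CB^{-2}D$. Altogether,
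$$2\mathcal Q(\varepsilon,(L\varepsilon)_y)\le-c_0B^{-1}D_1-cB^4D_2+CB^{-2}D+CD_2. \tag{4.5}$$

*Step 2: the rest of $\mathcal T$.* Let $k=\Lambda Q$ or $k=Q'$. By (F1), (3.2) and $yQ'=\Lambda Q-\frac12Q$, we have $(L\varepsilon,k)=(\varepsilon,yk)=0$. Moreover $|\phi-1-y/B|\le CB^{-2}y^2$ on $\mathbb R$. So (4.4) gives
$$|\mathcal Q(\varepsilon,k)|\le C(B^{-2}+B^4e^{-B/2})D^{1/2}\le CB^{-2}D^{1/2}.$$

Since $\Psi\le Ce^{|y|/2}$ and $\int\phi\le CB$, we also have
$$|\mathcal Q(\varepsilon,Z)|+|\mathcal Q(\varepsilon,R)|\le CD^{1/2}+C\int\phi|\varepsilon|\le CB^{1/2}D^{1/2}.$$
By Lemma 2 and (4.2),
$$\begin{aligned}|\mathcal Q(\varepsilon,\mathcal T-(L\varepsilon)_y)|&\le CB^{-2}D+CB^{1/2}D^{1/2}D_2^{1/2}+C_BaXD^{1/2}\\&\le CB^{-2}D+CB^3D_2+C_BaXD^{1/2}.\end{aligned}$$
Combining this with (4.5) and taking $B$ large, we obtain
$$2\mathcal Q(\varepsilon,\mathcal T)\le-cB^{-1}D+C_BaXD^{1/2}. \tag{4.6}$$

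*Step 3: the term $F$.* By (3.8), (3.9) and (4.2),
$$|\mathcal Q(\varepsilon,F)|=\Big|\int\big(U\varepsilon-(\Psi\varepsilon_y)_y\big)F\Big|\lesssim aXD^{1/2}+\delta D .$$

*Step 4: scaling and translation.* Integration by parts gives
$$2\mathcal Q(\varepsilon,\beta\Lambda\varepsilon+\gamma\varepsilon_y)-2\beta\mathcal Q(\varepsilon,\varepsilon)=-2\beta\int U\varepsilon^2-\int(\beta y+\gamma)(\Psi'\varepsilon_y^2+U'\varepsilon^2).$$
Distinguishing whether or not $|y|\le|\beta|^{-1/2}$, we have
$$|\beta y|\le|\beta|^{1/2}+\beta^6|y|^{11}. \tag{4.7}$$
The functions $\Psi'$ and $U'$ decay exponentially. So by (3.4), (3.9) and (4.2), the absolute value of the right side of the identity is
$$\lesssim\delta^{1/2}D+\beta^6\lesssim\delta^{1/2}D+a^6 .$$

*Step 5: the quintic terms.* The two terms containing $\Psi\eta^5\varepsilon_{yyy}$ cancel, and we get
$$\begin{aligned}-2\mathcal Q(\varepsilon,(\eta^5)_y)-2\int\Psi\eta^5\eta_s={}&-\frac{2\beta}3\int\Psi\eta^6+\int\Psi'\Big(\frac{1+\gamma+\beta y}3\eta^6-\eta^{10}\Big)\\&+2\int\eta^5\big[(U\varepsilon)_y-2\Psi'\varepsilon_{yy}-\Psi''\varepsilon_y+\Psi(V_{yyy}-G)\big].\end{aligned}$$
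The first term on the right, together with $2\beta\mathcal Q(\varepsilon,\varepsilon)$ from Step 4, equals $2\beta\mathcal F$.

We have $\int\omega\eta^6\lesssim a^6+\delta D$. By (4.7), the second term is therefore $\lesssim a^6+\delta D$.

By (3.9), the square bracket in the third term is bounded by a multiple of
$$a\omega+\omega(d+|\varepsilon_{yy}|)+(\omega+e^{y/B}\mathbf 1_{y<B+1})(|\varepsilon|+|\varepsilon_y|).$$
For the part $a\omega$ we use $a|\eta|^5\le a^6+\eta^6$. For the other parts we use $|\eta|^5\lesssim a^5+\delta|\varepsilon|$ and (4.2). The third term is thus $\lesssim a^6+a^5D^{1/2}+\delta D$.

*Conclusion.* By Lemma 1, $a^6\lesssim a^2X^2$ and $a^5\lesssim aX$. Adding (4.6) and Steps 3–5 gives
$$\mathcal F_s-2\beta\mathcal F\le-cB^{-1}D+C_B\big(\delta^{1/2}D+aXD^{1/2}+a^2X^2\big).$$
Young's inequality finishes the proof. ∎

We now fix $B$. From here on, $c$ and $C$ may depend on it.

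### 4.2. The mass flux

The next lemma controls the factor $a^2$ in Lemma 4.

**Lemma 5.** For $\delta$ small there is a function $M(s)$ with $|M|\le\rho^2$ and $M_s\le-ca^2+CD$.

*Proof.* For $A$ large, let $\zeta(y)=\psi(y-A)-\psi(-y-A)$ and $M=\int\zeta\eta^2$. Then
$$0<\zeta'\le C_A\omega,\qquad |\zeta'''|\le\tfrac14\zeta',\qquad |\zeta|\le\min\big(1,e^{(|y|-A)/4}\big).$$
In particular $|M|\le\rho^2$. By (3.6),
$$M_s=-3\int\zeta'\eta_y^2+\int\zeta'''\eta^2-\int(1+\gamma+\beta y)\zeta'\eta^2+\frac53\int\zeta'\eta^6+2\int\zeta\eta G .$$

By (3.9),
$$\Big|\int\zeta\eta G\Big|\le Ce^{-A/4}(a^2+D)$$
and
$$|\beta|\int|y|\zeta'\eta^2\le C_A|\beta|\,\|\eta\|_\infty\int|y|\omega|\eta|\le C_A\delta(a^2+D).$$
On $\pm[A,A+1]$ we have $\zeta'\ge c$ and $V=p\mp m_0b+O(e^{-A/2}a)$. Hence $\int\zeta'\eta^2\ge ca^2-C_AD$, with $c$ independent of large $A$. It follows that
$$M_s\le-\frac12\int\zeta'\eta^2+(Ce^{-A/4}+C_A\delta)(a^2+D)\le-\Big(\frac c2-Ce^{-A/4}-C_A\delta\Big)a^2+C_A'D .$$
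Fix $A$ large, and then take $\delta$ small. ∎

### 4.3. Proof of the Proposition

Let $\mathcal N=1+\lambda^{-2}\mathcal F$. By Lemma 3, $\mathcal N\simeq X^2/\lambda^2$, so $c\le\mathcal N\le C\delta^2\lambda^{-2}$. By Lemmas 4 and 5 there are universal constants $c_1,C_1>0$ such that
$$\mathcal N_s\le-c_1\lambda^{-2}D+C_1a^2\mathcal N,\qquad M_s\le-c_1a^2+C_1D .$$
Put $k=(C_1+1)/c_1$. For $\delta$ below a universal threshold,
$$e^{-kM}\big(e^{kM}\mathcal N\big)_s\le-c_1\lambda^{-2}D-a^2\mathcal N+kC_1D\mathcal N\le-\frac{c_1}2\lambda^{-2}D-a^2\mathcal N .$$
Since $|M|\le\rho^2$, integration gives
$$\mathcal N(s)+\int_0^s(\lambda^{-2}D+a^2)\,ds'\le Ce^{2k\rho^2}\lambda(t_0)^{-2}.$$
Together with (4.2), this proves the Proposition. ∎

## 5. Proof of the Theorem

We return to the $H^1$ solution $u$. Constants may now depend on $u$. By the Proposition, Lemma 1 and (3.9),
$$\|\varepsilon_y\|_2+a^2+\|\eta\|_\infty^2+|p|+|m|+|\gamma|\lesssim\lambda,\qquad |n_1|\lesssim d+a\lambda. \tag{5.1}$$
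Since $\lambda\to0$, we get $\|\eta_y\|_2\to0$, and hence $\lambda\|u_x\|_2\to\|Q'\|_2$. Also $\lambda^2\sigma_t=1+\gamma\to1$, so $\sigma$ has a limit $x_*\in\mathbb R\cup\{+\infty\}$.

### 5.1. The rate

Set
$$\xi=\int_{t_0}^t\lambda^{-2}dt'\in[0,\xi_*),\qquad \mu=\lambda^{1/2},\qquad g=\lambda^{-1/2}b,\qquad q=\frac m{2\lambda}.$$
Then $d\xi=\lambda\,ds$, the function $q$ is bounded, and $\xi_*<\infty$ if and only if $x_*<\infty$. With a dot denoting $d/d\xi$,
$$\dot\mu=-\tfrac12g+q\mu,\qquad \dot g=\lambda^{-3/2}n_1,\qquad T-t=\int_\xi^{\xi_*}\mu^4. \tag{5.2}$$

By (5.1) and (4.1),
$$\int_0^{\xi_*}(g^2+\dot g^2)\,d\xi=\int(b^2+\lambda^{-2}n_1^2)\,ds<\infty .$$
So $g$ has a finite limit $g_*$ at $\xi_*$, and $g_*=0$ if $\xi_*=\infty$. Moreover, as $\xi_0\uparrow\xi_*$,
$$|g(\xi)-g(\xi_0)|\le o(1)\,(\xi-\xi_0)^{1/2}\quad\text{uniformly for }\xi\in[\xi_0,\xi_*). \tag{5.3}$$

We have $\frac{d}{dt}\lambda^{5/2}=\frac52(-g+\lambda^{-1/2}m)\to-\frac52g_*$. Since $\lambda\to0$, this gives
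$$\frac{\lambda(t)^{5/2}}{T-t}\to\frac52g_*. \tag{5.4}$$
In particular $g_*\ge0$.

**Claim.** If $g_*=0$, then $\lambda=o((T-t)^{3/7})$.

*Proof.* Fix $K\ge1$. Let $\xi_0=\xi(t)$, $\mu_0=\mu(\xi_0)$ and $\ell=K\mu_0^{2/3}$. We let $t\uparrow T$, so that $\ell\to0$.

We first check that $\xi_0+\ell<\xi_*$ for $t$ close to $T$. This is clear if $\xi_*=\infty$. Otherwise, (5.3) gives $g(\xi)=o((\xi_*-\xi)^{1/2})$. Integrating the first equation of (5.2) backwards from $\mu(\xi_*)=0$ then gives $\mu_0=o((\xi_*-\xi_0)^{3/2})$. Thus $\ell=o(\xi_*-\xi_0)$.

On $[\xi_0,\xi_0+\ell]$ define
$$\Phi(\xi)=\exp\Big(-\int_{\xi_0}^\xi q\Big)=1+o(1),\qquad P(\xi)=\int_{\xi_0}^\xi\Phi .$$
Then $\frac{d}{d\xi}(\Phi\mu)=-\frac12\Phi g$. By (5.3) and $\ell^{3/2}=K^{3/2}\mu_0$, we have uniformly on this interval
$$\Phi(\xi)\mu(\xi)=\mu_0-\tfrac12g(\xi_0)P(\xi)+o(\mu_0).$$

Since $\mu(\xi_0+\ell)>0$, it follows that $\frac12g(\xi_0)P(\xi_0+\ell)\le(1+o(1))\mu_0$. On $[\xi_0,\xi_0+\ell/2]$ we have $0\le P\le(\frac12+o(1))P(\xi_0+\ell)$. Hence $\mu\ge\mu_0/3$ there, whatever the sign of $g(\xi_0)$. By (5.2), for $t$ close to $T$,
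$$T-t\ge\frac\ell2\Big(\frac{\mu_0}3\Big)^4=\frac K{162}\,\lambda(t)^{7/3}.$$
As $K$ is arbitrary, the claim follows. ∎

### 5.2. The residue

Let $r=u-Q_{\lambda,\sigma}=\lambda^{-1/2}\eta((x-\sigma)/\lambda)$. By (5.1) and conservation of mass, $r$ is bounded in $L^2\cap L^\infty$.

*No mass escapes to infinity.* Let $\vartheta$ be smooth, with $\vartheta$ and its first three derivatives bounded. By (3.6),
$$\frac d{dt}\int\vartheta r^2=\int\Big(-3\vartheta'r_x^2+\vartheta'''r^2+\frac53\vartheta'r^6\Big)dx+\frac2{\lambda^3}\int\vartheta(\sigma+\lambda y)\,\eta G\,dy .$$
For $H^1$ solutions this holds in integrated form, by approximation.

We have $\|r_x\|_2^2\lesssim1+\lambda^{-2}a^2$. By (3.9), the right side is bounded in absolute value by $C\|\vartheta\|_{C^3}\,\kappa(t)$, where
$$\kappa=1+\lambda^{-3}\Big(a^2+\int\omega(\varepsilon^2+\varepsilon_y^2)\Big).$$
By (4.1), $\kappa\in L^1(t_0,T)$.

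For $K\ge1$ take $\vartheta=1-\chi(|x|-K)$. Then, for $t_1\le t<T$,
$$\int_{|x|>K+1}r(t)^2\le\int_{|x|>K}r(t_1)^2+C\int_{t_1}^T\kappa .$$
Letting $K\to\infty$ and then $t_1\uparrow T$, we obtain
$$\lim_{K\to\infty}\limsup_{t\uparrow T}\int_{|x|>K}r(t)^2=0. \tag{5.5}$$

*Compactness.* Let $v=\lambda^{-1/2}\varepsilon((x-\sigma)/\lambda)$. By (5.1),
$$\|v\|_\infty+\|v_x\|_2\lesssim1,\qquad r=v+g\,Z\Big(\frac{x-\sigma}\lambda\Big)+O_{L^\infty}(\lambda^{1/2}).$$
Moreover, $v$ vanishes at a point of $\sigma+\lambda[B,B+1]$.

Let $t_n\uparrow T$. By the Arzelà–Ascoli theorem, a subsequence of $v(t_n)$ converges locally uniformly to some $v^*$ with $v^*_x\in L^2$. If $x_*$ is finite, then $v^*(x_*)=0$. Along this subsequence, $r(t_n)$ converges boundedly and almost everywhere to
$$u^*=\begin{cases}v^*-m_0g_*\operatorname{sgn}(x-x_*)&\text{if }x_*<\infty,\\ v^*&\text{if }x_*=\infty.\end{cases} \tag{5.6}$$
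The second line uses $g_*=0$. By (5.5), the convergence holds in $L^2(\mathbb R)$.

*Uniqueness of the limit.* Let $\varphi\in C_c^\infty(\mathbb R\setminus\{x_*\})$. On the support of $\varphi$, $Q_{\lambda,\sigma}\to0$ uniformly, so $u$ stays bounded there. Thus
$$\frac d{dt}\int u\varphi=\int u\varphi'''+u^5\varphi'$$
is bounded, and $\int r(t)\varphi$ converges as $t\uparrow T$. So $u^*$ does not depend on the subsequence, and $r(t)\to u^*$ in $L^2$.

### 5.3. Conclusion

Suppose $g_*>0$. Then $x_*$ is finite. By (5.6) and $v^*(x_*)=0$, we have $u^*(x_*\mp)=\pm J$ with $J=m_0g_*$, and $\operatorname{sgn}(x-x_*)u^*\in H^1$. Since $\frac52g_*=10J/\|Q\|_{L^1}$, (5.4) gives alternative (I).

Suppose $g_*=0$. Then (5.6) gives $u^*=v^*\in H^1$, and the Claim gives alternative (II).

This proves the Theorem. The Corollary follows from the Theorem and [MM2, Lemma 1]. ∎
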